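\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newcommand{\cH}{\mathcal H}\newcommand{\cL}{\mathcal L}\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}\newcommand{\cJ}{\mathcal J}\newcommand{\cO}{\mathcal O}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}\newcommand{\F}{\mathbb F}\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\Spec}{Spec}

\title{Structure Theory for 2D Classical Superintegrable Systems\\ of Arbitrary Order: Polynomial Closure\\ and an ADE Classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The symmetry algebra of a 2nd order superintegrable system in 2D is governed by one relation $\cR^2=F(\cH,\cL_1,\cL_2)$, where $\cR=\{\cL_1,\cL_2\}$ and $F$ is a polynomial. At higher order such relations have been found one family at a time. We prove that every superintegrable system on an analytic Riemannian surface has noncommuting polynomial constants of the motion that obey a relation of this form. The order, the potential and the magnetic field are arbitrary, and no separation of variables is assumed. More precisely, there is an alternative. Either some constant independent of $\cH$ acts locally nilpotently on the symmetry algebra, or $\cH,\cL_1,\cL_2,\cR$ generate all polynomial constants, once a single polynomial in $\cH$ is inverted, and the relation is a deformation of a Kleinian singularity of type $A_r$, $D_r$, $E_6$, $E_7$ or $E_8$. The second case holds whenever a regular energy level is compact. Types $A$ and $D$ account for the raising and lowering symmetries of Kalnins and Miller. Every type occurs. In particular we construct metrics whose Killing tensors are generated by the metric and three tensors of ranks $(3,4,6)$, $(4,6,9)$ or $(6,10,15)$.
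\end{abstract}

\section{Introduction}

A classical Hamiltonian system on a connected $n$-dimensional manifold $M$,
\begin{equation}\label{ham}
\cH=\sum_{j,l=1}^n g^{jl}(\mathbf x)\big(p_j-a_j(\mathbf x)\big)\big(p_l-a_l(\mathbf x)\big)+V(\mathbf x),
\end{equation}
is superintegrable if it has $2n-1$ functionally independent constants of the motion $\cS_1=\cH,\cS_2,\dots,\cS_{2n-1}$ that are globally defined and polynomial in the momenta. We take all data to be real analytic or holomorphic, and write $k_0=\R$ or $k_0=\C$ accordingly. The metric is nondegenerate, and $\{x_j,p_l\}=\delta_{jl}$. By the \emph{symmetry algebra} $A$ we mean the Poisson algebra of all $k_0$-valued polynomial constants of the motion. A finite set of constants \emph{closes polynomially} (or \emph{rationally}) if the bracket of any two members is a polynomial (or a rational function) in $\cH$ and the members of the set.

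Closure is what allows a superintegrable system to be studied by algebra alone. For 2nd order systems in 2D it is well understood \cite{DY,KKM}. The typical algebra is generated by $\cH$, two constants $\cL_1,\cL_2$ and $\cR=\{\cL_1,\cL_2\}$, with
\begin{equation}\label{structure}
\cR^2=F(\cH,\cL_1,\cL_2),\qquad
\{\cL_1,\cR\}=\frac12\frac{\partial F}{\partial \cL_2},\qquad
\{\cL_2,\cR\}=-\frac12\frac{\partial F}{\partial \cL_1},
\end{equation}
for a cubic polynomial $F$. The last two equations follow from the first. At higher order, relations of this kind have been computed for many particular systems, e.g.\ \cite{KM11,MW,VDS}. For the extended Kepler--Coulomb systems in 3D, Kalnins and Miller \cite{KM12} found generators that close rationally but not polynomially. They suggested that rational closure is common, and that nonpolynomial raising and lowering symmetries underlie the structure theory. In 2D, a polynomial algebra on four generators has long been the expected structure, see \cite{BDK} and the recent survey \cite{TLW}.

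We know of two earlier results that hold at every order. Matveev \cite{Mat} proved that for a superintegrable geodesic flow the bracket of two polynomial constants is an algebraic function of the basic ones, see also \cite[Section~8]{BKM}. Escobar-Ruiz, Azuaje and Gordiano \cite{EAG} obtained relations (\ref{structure}) from local Hamilton--Jacobi coordinates, but the constants so produced need not be polynomial in the momenta or globally defined. Neither result decides whether polynomial constants can be chosen to close polynomially, or which algebras can arise.

Here we answer both questions for $n=2$. We assume that
\begin{equation}\label{nonnull}
\text{either $V$ is constant or }\ \sum g^{jl}\,\partial_jV\,\partial_lV\not\equiv0 .
\end{equation}
This is automatic for a real Riemannian system. In the Lorentzian and complex cases it excludes only potentials with nonzero null gradient. Call a finite subset of $A$ \emph{complete} if there is a fixed polynomial $h\neq0$ such that every element of $A$, multiplied by a suitable power of $h(\cH)$, is a polynomial in $\cH$ and the members of the subset.

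We prove that a complete set that closes polynomially always exists, and that there are always polynomial constants with $\cR\ne0$ satisfying (\ref{structure}) for a polynomial $F$. Our main result, Theorem~\ref{main}, is the following alternative. Either some constant independent of $\cH$ acts locally nilpotently on $A$, as a translation does for the free particle. Or one can choose $\cL_1,\cL_2,\cR$ to be complete, with $F=F_0+(\text{terms of lower weight})$ and $F_0$ equivalent to one of the simple singularities
\begin{equation}\label{ADE}
\begin{gathered}
A_r:\ \cL_1^2+\cL_2^{r+1}\quad(r\ge1),\qquad D_r:\ \cL_1^2\cL_2+\cL_2^{r-1}\quad(r\ge4),\\
E_6:\ \cL_1^3+\cL_2^4,\qquad E_7:\ \cL_1^3+\cL_1\cL_2^3,\qquad E_8:\ \cL_1^3+\cL_2^5 .
\end{gathered}
\end{equation}
Real systems with a compact regular energy level are of the second kind. Every entry of the list occurs.

The proof treats the orbits of generic energy as an algebraic surface, on which the orbits through a given point of $M$ form a rational curve. This point of view comes from minitwistor theory \cite{Hit82,HN}, and Hitchin \cite{Hit24} has studied such curves on deformed Kleinian singularities in connection with ALE metrics. Our treatment of the boundary of the surface is in the spirit of the theory of open surfaces of negative Kodaira dimension \cite{MiyBook}. As abstract algebras, deformations of Kleinian singularities of types $A$ and $D$ are familiar \cite{Hod,Levy}, and constants built from polyhedral invariants appear in angular Calogero models \cite{CL}. What we add is that superintegrability forces this structure.

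In Section~\ref{review} we collect the facts that we use and show that rational closure holds in every dimension. In Section~\ref{surface} we construct the surface of orbits. Section~\ref{closure} proves polynomial closure, and Section~\ref{relations} derives the structure relations and the raising and lowering symmetries. In Section~\ref{examples} we construct systems of every type. Section~\ref{final} lists what remains open.

\section{Review of polynomial constants and algebraic surfaces}\label{review}

\subsection{Rational closure in $n$ dimensions}\label{ratclosure}

Since $M$ is connected and analytic, $A$ is a domain. Let $\K$ be its field of fractions. The leading part of a constant of order $m$ is a Killing tensor, and the Killing tensors of rank $m$ form a space of dimension at most $\frac1n\binom{n+m}{m+1}\binom{n+m-1}{m}$, see \cite{Tho}. Hence the constants of order $\le m$ form a space of dimension $O(m^{2n-1})$.

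Suppose that $\cS_1,\dots,\cS_{2n-1}$ are independent and of order $\le\ell$, and that $N$ elements of $A$, of order $\le\ell'$, are linearly independent over $k_0(\cS_1,\dots,\cS_{2n-1})$. Multiplying them by the monomials of degree $\le m$ in the $\cS_j$ gives $N\binom{m+2n-1}{2n-1}$ linearly independent constants of order $\le\ell m+\ell'$. Letting $m\to\infty$ we obtain a bound on $N$ that does not involve $\ell'$. So $\K$ is a finite extension of $k_0(\cS_1,\dots,\cS_{2n-1})$. It has a primitive element in $A$, and we conclude with a small sharpening of Matveev's theorem.

\begin{theorem}\label{rational}
For any superintegrable system \eqref{ham} there is one further polynomial constant $\cS_{2n}$ such that every polynomial constant is a rational function of $\cS_1,\dots,\cS_{2n}$. In particular these $2n$ constants close rationally.
\end{theorem}

We also need a division property. \emph{If $\cS\in\K$ is, over some coordinate ball, a polynomial in the momenta with meromorphic coefficients, then $\cS\in A$.} Write $\cS=\cS'/\cS''$ with $\cS',\cS''\in A$. The hypothesis says that a linear system with analytic coefficients has a meromorphic solution. This is an equality of generic ranks, so it holds over every coordinate ball. The polar set of $\cS$, after local complexification if $k_0=\R$, therefore consists of the full cotangent spaces over a hypersurface. But the polar set of a meromorphic constant of the motion is invariant under the flow, and every hypersurface is crossed by some trajectory. So there are no poles.

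\subsection{Facts about surfaces}

We use the following results on projective surfaces over an algebraically closed field of characteristic zero.

\begin{itemize}
\item[(S1)] (Hodge index.) The irreducible curves orthogonal to a class of positive square are finite in number and have a negative definite intersection matrix. If a $\Q$-divisor $E$ is supported on such curves $B_j$ and $E\cdot B_j\le0$ for all $j$, then $E\ge0$.

\item[(S2)] (Zariski--Fujita \cite[Section~2.1]{Laz}.) A line bundle that is ample on its base locus has a base point free multiple.

\item[(S3)] (Testa, V\'arilly-Alvarado and Velasco \cite{TVV}.) A smooth rational surface with $-K$ big has a finitely generated Cox ring. Hence $\bigoplus_{m_i\ge0}H^0(\sum m_iE_i)$ is finitely generated for any finite set of divisors $E_i$.

\item[(S4)] (\cite[Chapters 2--4]{KoMo}.) A normal surface $Y$ with a reduced curve $\Delta$ is \emph{dlt} if it has quotient singularities and, at each point of $\Delta$, either $Y$ is smooth and $\Delta$ has simple normal crossings, or the pair is locally the quotient of a plane and a coordinate axis by a cyclic group acting freely off the origin. If a component $B$ meets the rest of $\Delta$ in $\nu$ points, then $(K_Y+\Delta)\cdot B\ge\nu-2$. If $(K_Y+\Delta)\cdot B<0$ and $B^2<0$, then $B$ can be contracted, and the result is projective and dlt. If $E$ is a Weil divisor with $E-K_Y$ ample, then $H^1(Y,\cO(E))=0$.

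\item[(S5)] (Watanabe \cite{Wat}.) Let $B$ be an ample $\Q$-Cartier Weil divisor on a normal surface $Y$. If $H^1(Y,\cO(jB))=0$ for all integers $j$, then $\bigoplus_jH^0(jB)$ is Cohen--Macaulay, with canonical module $\bigoplus_jH^0(K_Y+jB)$.

\item[(S6)] (Flenner \cite{Fle}, Watanabe \cite{Wat}.) A normal positively graded ring of dimension two whose canonical module lies in positive degrees has rational singularities. A rational Gorenstein surface singularity is Du Val. It is a double point of a hypersurface, and 2-forms on its smooth part stay regular on a resolution \cite{KoMo}.
\end{itemize}

\section{The surface of orbits of a 2D superintegrable system}\label{surface}

From now on $n=2$, the system is superintegrable, and (\ref{nonnull}) holds. Put
\[
k=k_0(\cH),\qquad A_k=k\cdot A\subset\K .
\]
By Theorem~\ref{rational}, $\K$ is the function field of a surface over $k$. The Poisson bracket is $k$-bilinear on $\K$. It is not zero, because three independent functions on a 4-dimensional phase space cannot all commute. Its inverse is the rational 2-form
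\[
\omega=\frac{df\wedge dg}{\{f,g\}},
\]
which does not depend on the choice of noncommuting $f,g\in\K$.

\subsection{The constants as Laurent polynomials}

Fix a small complex coordinate ball, and let $\F$ be its field of meromorphic functions. Over this ball
\[
\cH=uv+V,\qquad p_1dx_1+p_2dx_2=u\alpha+v\beta+\gamma,
\]
where $u,v$ have degree one in the momenta and $\alpha,\beta,\gamma$ are 1-forms on the ball with $\alpha\wedge\beta\neq0$. For $f\in\F$ put $e_1f=\{f,v\}$ and $e_2f=\{f,u\}$. Then $e_1,e_2$ is a frame, and
\[
\{f,\cH\}=u\,e_1f+v\,e_2f,\qquad \sum g^{jl}\,\partial_jf\,\partial_lf=e_1f\cdot e_2f .
\]
Let $\Lambda=\F(\cH)$. The substitution $v=(\cH-V)/u$ embeds $\K$ in $\Lambda(u)$. Since $\C(\cH)$ is algebraically closed in $\Lambda(u)$, the field $k$ is algebraically closed in $\K$. We claim that
\begin{equation}\label{laurent}
A_k=\K\cap\Lambda[u,u^{-1}].
\end{equation}

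The left side is clearly contained in the right. Take $\cS$ in the right side and write it in lowest terms over $\F[u,v]$. Each irreducible factor $\phi$ of its denominator divides $\{\phi,\cH\}$. Also $\phi$ is $u$, or $v$, or a monic irreducible polynomial $\chi\in\F[\cH]$ other than $\cH-V$.

In the last case $\{\chi,\cH\}=u\,e_1\chi+v\,e_2\chi$. Modulo $\chi$, the elements $u,v$ are linearly independent over $\F[\cH]/(\chi)$. So $\chi$ divides $e_1\chi$ and $e_2\chi$, which have lower degree, and thus $\chi$ has constant coefficients. If $\phi=u$ then $e_2V=0$, so $V$ is constant by (\ref{nonnull}), and $u$ divides $\cH-V\in\C[\cH]$. The case $\phi=v$ is the same. Hence the denominator divides a nonzero element of $k_0[\cH]$, and (\ref{laurent}) follows from the division property.

\subsection{Zeros and poles of the 2-form}

Let $X$ be a smooth projective surface over $k$ with function field $\K$. It is geometrically integral. The inclusion $\K\subset\Lambda(u)$ defines a morphism
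\[
c:\PP^1_\Lambda\longrightarrow X,
\]
the curve of orbits through the generic point of $M$. We call the closed points of $\PP^1_\Lambda$ \emph{places}, and their images in $X$ their \emph{centers}. Places other than $u=0,\infty$ are \emph{finite}.

Let $d$ act on the variables $x_1,x_2,u$, with $\cH$ held fixed. The symplectic form restricts on an energy level to
\[
\sigma=-d(u\alpha+v\beta+\gamma),
\]
and its kernel is spanned by the Hamiltonian vector field. For constants of the motion, $df\wedge dg=\{f,g\}\sigma$. Thus $\omega$ pulls back to $\sigma$.

Fix a place, with uniformizer $\tau$ equal to $1/u$ or to a monic irreducible polynomial in $\Lambda[u]$. Define the order of a differential form as the least order of its coefficients in the basis built from $dx_1,dx_2,d\tau/\tau$. The dual derivations $\partial_1,\partial_2,\tau\partial_\tau$ do not lower order, so
\begin{equation}\label{orders}
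\ord(df\wedge dg)\ge\ord f+\ord g .
\end{equation}
Let $\iota$ denote contraction with $\tau\partial_\tau$. The contraction of $\sigma$ with $u\partial_u$ is $v\beta-u\alpha$. It follows that
\begin{equation}\label{sigmaorder}
\ord\sigma=\ord\iota\sigma=-1\ \text{ at }0\text{ and }\infty,\qquad
\ord\sigma\le\ord\iota\sigma=1\ \text{ at finite places}.
\end{equation}
In particular the centers of $0$ and $\infty$ are not the generic point of $X$, for then (\ref{orders}) would give $\ord\sigma\ge0$.

Suppose that the center of a place is a closed point. By (\ref{orders}), applied to local parameters, every 2-form regular at that point has order at least $2$. So the point lies on the polar curve of $\omega$, and there are only finitely many such places. Now blow up the center repeatedly. If it is still a closed point after $j$ steps, then a local generator of the 2-forms at the original point has order at least $j+2$. The process therefore stops. We may assume that \emph{no center is a closed point}.

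Next let the center be the generic point of a curve $\Gamma$. Choose $f\in\K$ with a simple zero along $\Gamma$, and $g\in\K$ whose restriction $\bar g$ to $\Gamma$ is transcendental over $k$. Then $\ord=e\cdot\ord_\Gamma$ on $\K$, where $e=\ord f\geq1$, and $\ord_\Gamma\omega=-\ord_\Gamma\{f,g\}$. The coefficient of $dx_j$ in $\iota(df\wedge dg)$ is
\[
(\tau\partial_\tau f)\,\partial_jg-(\partial_jf)\,\tau\partial_\tau g=e f\,\partial_jg+(\text{terms of order}>e).
\]
The residue field of the place is finite over $\Lambda$. An element of it that is killed by $\partial_1$ and $\partial_2$ has a minimal polynomial with coefficients in $\C(\cH)$, so it is algebraic over $k$. Hence some $\partial_j\bar g\neq0$, and $\iota(df\wedge dg)$ has order exactly $e$. Comparison with (\ref{sigmaorder}) gives
\[
e\,(1+\ord_\Gamma\omega)=\begin{cases}1&\text{at a finite place,}\\-1&\text{at $0$ and $\infty$.}\end{cases}
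\]
So $e=1$, and $\ord_\Gamma\omega$ is $0$ in the first case and $-2$ in the second.

Let $D$ be the reduced curve formed by the centers of $0$ and $\infty$. Call an irreducible curve \emph{hidden} if $c$ does not meet it. We have shown that
\begin{equation}\label{divomega}
c^*D=[0]+[\infty],\qquad \dv\omega=-2D+(\text{a combination of hidden curves}).
\end{equation}
By (\ref{laurent}), $A_k$ is the ring of functions on $X$ with poles only on $D$ and on hidden curves. Further blowing up preserves these statements, and the new exceptional curves are hidden.

\subsection{The hidden curves}

Let $C\subset X_\Lambda$ be the image curve of $c$. We show that $C^2>0$. A derivation $\xi=b_1e_1+b_2e_2$ of $\Lambda$, with $b_j\in\Lambda$, acts on $\cO_X\otimes_k\Lambda$ through the second factor. If $\psi$ is a local equation of $C$, the expressions $\xi(\psi)/\psi$ define a section of $\cO(C)|_C$ that depends linearly on $\xi$.

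Suppose this section vanishes. Then $\xi$ induces a derivation of the function field of $C$ that kills $\K$. It extends to a derivation $\xi+b\,\partial_u$ of $\Lambda(u)$, which lies in the kernel of $\sigma$. So $\xi$ is proportional to $ue_1+(\cH-V)u^{-1}e_2$. Since $b_1,b_2$ do not depend on $u$, this forces $\xi=0$. Thus $\cO(C)|_C$ has two independent sections, and its degree $C^2$ is positive.

By (S1), the hidden curves $B_1,\dots,B_s$ are finite in number and negative definite. Also $X$ is rational over $\bar k$. Indeed, the Albanese map contracts the rational curve $C$, so it is constant by the Hodge index theorem. The plurigenera vanish, because $C$ is nef and $\deg c^*K_X=-4$. Castelnuovo's criterion now applies.

In summary: $X$ is a geometrically rational surface, the hidden curves are negative definite, and $A_k$ is the ring of regular functions on the complement of $D\cup\bigcup B_j$, where $\omega$ has no zeros or poles.

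\section{Polynomial closure}\label{closure}

Let $A^{(m)}$ be the space of elements of $A_k$ with a pole of order $\le m$ along $D$. By (\ref{orders}) and (\ref{sigmaorder}),
\begin{equation}\label{lowers}
\{A^{(m)},A^{(m')}\}\subset A^{(m+m'-1)} .
\end{equation}
We show that the graded ring $\bigoplus_{m\ge0} A^{(m)}$ is finitely generated. For this we may pass to $\bar k$ and contract hidden $(-1)$-curves until none is left, which does not change the ring. Then $K_X\cdot B_j\ge0$ for all $j$.

Let $D^*=D+\sum b_jB_j$ be the $\Q$-divisor orthogonal to every $B_j$. By (S1) it is effective, and $\dv f+mD^*\ge0$ for nonzero $f\in A^{(m)}$. Since $A_k$ has transcendence degree two, $D^*$ is big. By (\ref{divomega}),
\[
-K_X=2D^*+E
\]
with $E$ supported on the hidden curves. Here $E\cdot B_j\le0$, so $E\ge0$ and $-K_X$ is big. By (S3) the ring $\bigoplus H^0(mD+\sum m_jB_j)$ is finitely generated, and $\bigoplus A^{(m)}$ is a quotient of it.

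We return to the field $k$. As $A^{(0)}=k$, there are elements $y_i\in A^{(w_i)}$, finitely many and with $w_i\geq1$, such that $A^{(m)}$ is spanned by the monomials of weight $\le m$. By (\ref{lowers}), $\{y_i,y_j\}$ is a combination of monomials of weight $w<w_i+w_j$. Put
\begin{equation}\label{rescale}
\cL_i=h(\cH)^{w_i}y_i .
\end{equation}
In $\{\cL_i,\cL_j\}$ the coefficient of a monomial of weight $w$ acquires the factor $h^{w_i+w_j-w}$. So for a suitable polynomial $h$ the $\cL_i$ lie in $A$ and close polynomially.

Finally, \emph{any finite subset of $A$ that generates $A_k$ over $k$ is complete}. Let $A_0$ be the algebra it generates over $k_0[\cH]$, and fix $f,g\in A_0$ with $\{f,g\}\ne0$. The generic fiber of $A_0$ is a geometrically integral surface. So for all but finitely many monic irreducible $\chi\in k_0[\cH]$, with complex root $\varepsilon$, the ring $A_0/\chi A_0$ is a domain of dimension two, $V\not\equiv\varepsilon$, and $\{f,g\}$ does not vanish identically on the level $\cH=\varepsilon$. Then $f,g$ are algebraically independent on that level. Hence
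\[
A_0/\chi A_0\longrightarrow\F[u,v]/(\cH-\varepsilon)
\]
is injective. It follows that if $\cS\in A$ and $\chi\cS\in A_0$, then $\cS\in A_0$. Only the finitely many exceptional $\chi$ are ever needed as denominators. In summary:

\begin{theorem}\label{closes}
Every 2D superintegrable system satisfying \eqref{nonnull} has a complete set of polynomial constants of the motion that closes polynomially.
\end{theorem}

\section{Structure relations for the symmetry algebra}\label{relations}

The filtration by poles along $D$ gives no control on the number of generators. To obtain the structure relations we replace $D$ by a better curve at infinity.

\subsection{The affine surface and its boundary}

Return to the surface $X$ of Section~\ref{surface}, and blow up so that $D\cup\bigcup B_j$ has simple normal crossings over $\bar k$. This curve supports a nef and big effective divisor, namely the positive part in the Zariski decomposition of $D^*$. Let $\Delta$ be the connected component that contains its support. It is defined over $k$. It contains a component of $D$, because the hidden curves are negative definite.

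Suppose that a nef divisor supported on $\Delta$ is positive on a component. Adding a small multiple of that component keeps it nef and makes it positive on the neighboring components. Repeating this, we find an effective divisor $N$ with support $\Delta$ that is positive on every component. We may take it Galois invariant.

By (S2), a multiple of $N$ defines a birational morphism $\pi:X\to Y$ onto a normal projective surface. It contracts exactly the curves disjoint from $\Delta$. The complement $W=Y\setminus\Delta$ is affine, and by normality
\[
W=\Spec A_k .
\]
The form $\omega$ has no zeros or poles along curves of $W$.

Next, $H^0(Y,K_Y)=0$. A section has the form $f\omega$, where $f$ is regular off $\Delta$ and vanishes on the components of $D$ in $\Delta$. As an element of $\Lambda(u)$, such an $f$ has no pole and at least one zero, so $f=0$. By duality $H^2(Y,\cO)=0$. The exact sequence
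\[
0=H^1(X,\cO)\longrightarrow H^0(Y,R^1\pi_*\cO)\longrightarrow H^2(Y,\cO)=0
\]
shows that $W$ has rational singularities. Since $K_W=0$, they are Du Val. So $\omega$ has no pole on a contracted curve, and $D\subset\Delta$.

By (S1) we can add to $N$ a nonnegative combination of the hidden curves in $\Delta$ so that the sum $P$ is orthogonal to them. Then $P$ is nef and $P\cdot D>0$. By (\ref{divomega}), $(K_Y+\Delta)\cdot P=-D\cdot P$. Thus $(Y,\Delta)$ is a dlt compactification of $W$, its boundary is geometrically connected, and
\begin{equation}\label{negative}
(K_Y+\Delta)\cdot P<0\quad\text{for some nef effective $\Q$-divisor $P$ supported on $\Delta$.}
\end{equation}

\subsection{Reduction of the boundary}

By (\ref{negative}) some $k$-irreducible component $B$ of $\Delta$ has $(K_Y+\Delta)\cdot B<0$. Its components over $\bar k$ are conjugate, and by (S4) each meets the rest of $\Delta$ at most once. So either they are disjoint, or there are two of them, they meet once, and they make up all of $\Delta$. In the latter case $P$ is a multiple of $B$, so $B^2\ge0$.

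If $B^2<0$, we can therefore contract $B$ over $k$, by a morphism $\varphi:(Y,\Delta)\to(Y',\Delta')$ of dlt pairs. We have $K_Y+\Delta=\varphi^*(K_{Y'}+\Delta')+bB$ with $b>0$, so (\ref{negative}) holds for $\varphi_*P$. After finitely many steps we reach a component $B$ with
\[
(K_Y+\Delta)\cdot B<0,\qquad B^2\ge0 .
\]

Suppose that $B^2>0$ and that $\Delta$ is reducible over $\bar k$. By the Hodge index theorem $B$ is geometrically connected, and there are two possibilities.

First, $B$ may be geometrically irreducible. Then it meets the rest of $\Delta$ in one node, which is $k$-rational. The weighted blow-up of this node with coprime weights $(m,m')$ lowers $B^2$ by $m/m'$. If we add the exceptional curve to the boundary, the new $K+\Delta$ is the pullback of the old one. So we can make $B^2=0$ and keep $(K_Y+\Delta)\cdot B<0$.

Second, $\Delta=B$ may consist of two conjugate curves that meet once. Their self-intersections are equal, and at most $1$ by the Hodge index theorem. Blow up the node and add the exceptional curve to the boundary. The pair is still dlt and satisfies (\ref{negative}). The two curves become disjoint, with self-intersection $\le0$. If it is negative, contract them as before. The boundary is then the image of the exceptional curve.

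We conclude that $W$ has a compactification $(Y,\Delta)$ over $k$, with quotient singularities, of one of two kinds:
\begin{itemize}
\item[(a)] some $k$-irreducible component $B$ of $\Delta$ has $B^2=0$ and $(K_Y+\Delta)\cdot B<0$;
\item[(b)] $\Delta=B$ is geometrically irreducible, $(Y,B)$ is dlt, and (\ref{negative}) holds.
\end{itemize}

\subsection{A boundary curve of square zero}

In case (a) we have $K_Y\cdot B<0$, so the Riemann--Roch theorem on a resolution shows that $h^0(mB)$ is unbounded. Thus some nonconstant $y\in A_k$ has polar divisor $mB$. Its zero divisor is disjoint from $B$, because $B^2=0$. So $y$ is a morphism $Y\to\PP^1$.

Let $\Gamma$ be a component of a general fiber over $\bar k$. It is smooth, it avoids the singular points of $Y$, and its numerical class is a positive multiple of $B$. Hence $\Gamma^2=0$ and $(K_Y+\Delta)\cdot\Gamma<0$. Also $\Delta\cdot\Gamma\ge1$, since $W$ is affine. By adjunction $\Gamma$ is rational and $\Delta\cdot\Gamma=1$. So $\Gamma\cap W$ is an affine line.

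The vector field $\{\,\cdot\,,y\}$ is tangent to this line and has no zero on it, so it is a translation. Each $f\in A_k$ restricts to a polynomial on the line, of degree bounded by the pole order of $f$ along $\Delta$. Hence some power of $\{\,\cdot\,,y\}$ kills $f$. That is, $y$ \emph{acts locally nilpotently} on $A_k$.

\subsection{An irreducible boundary}

In case (b), the curve $B$ has $B^2>0$ and $\dv\omega=-(a+1)B$ for an integer $a>0$. Indeed $P$ is a multiple of $B$, so $B$ is nef and (\ref{negative}) reads $aB^2>0$. Every other curve meets $B$, so $B$ is ample. Filter $A_k$ by pole order along $B$, and put
\[
T=\bigoplus_{j\ge0}H^0(Y,jB)\,s^j,\qquad G=T/sT .
\]
Then $G$ is the associated graded ring of $A_k$. It is a domain of dimension two with $G_0=k$. In particular the only units of $A_k$ are the nonzero elements of $k$.

We determine $G$ over $\bar k$. By (S4), $H^1(Y,\cO(jB))=0$ for $j\ge-a$, and by duality this holds for all $j$. By (S5), $T$ is Cohen--Macaulay and its canonical module is free on a generator of degree $a+1$. So $G$ is Gorenstein, and its canonical module is generated in degree $a>0$.

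The ring $G$ is also normal. Near a point of $B$ the pair is the quotient of $(\mathbb A^2,\{z_1=0\})$ by a cyclic group. Over this neighborhood, the complement of the vertex in $\Spec T$ is the quotient of $\mathbb A^2\times\mathbb G_m$ by a free action of that group, and $s$ is a unit times $z_1$. So $\Spec G$ is smooth away from its vertex. Being Cohen--Macaulay, it is normal. By (S6) the vertex is a smooth point or a Du Val singularity.

We now work over $k$ again. If the vertex is smooth, then $A_k$ is a polynomial ring $k[y_1,y_2]$ and $\{y_1,y_2\}$ is a unit. So $y_2$ acts locally nilpotently.

Otherwise $G$ has three homogeneous generators, of weights $w_1,w_2,w_3$, and one relation $\Phi_0$, of weight $w$ and multiplicity two. Lifting them, we get
\[
A_k=k[y_1,y_2,y_3]/(\Phi),\qquad \Phi=\Phi_0+(\text{terms of lower weight}),\qquad w_1+w_2+w_3-w=a>0 .
\]
The forms $\omega$ and $dy_1\wedge dy_2/\Phi_{y_3}$ both generate the canonical sheaf, so their ratio is a unit. Thus for some nonzero $\lambda\in k$,
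\begin{equation}\label{nambu}
\{y_1,y_2\}=\lambda\Phi_{y_3},\qquad\{y_2,y_3\}=\lambda\Phi_{y_1},\qquad\{y_3,y_1\}=\lambda\Phi_{y_2}.
\end{equation}

Suppose that $\Phi_0$ contains a quadratic monomial in variables of different weights, say $y_1y_2$ with $w_1>w_2$. Then $\Phi$ has degree one in $y_1$, and the coefficient of $y_1$ is a nonzero multiple of $y_2$ plus a polynomial in $y_3$. Taking this coefficient as the new $y_2$, we have $\Phi=y_1y_2+\Psi(y_2,y_3)$. By (\ref{nambu}), bracketing with $y_2$ sends $y_3$ into $k[y_2]$ and $y_1$ into $k[y_2,y_3]$. So $y_2$ acts locally nilpotently.

In the remaining case the quadratic part of $\Phi_0$ involves only variables of weight $w/2$. After a linear change it contains $y_3^2$, and completing the square gives
\[
\Phi=y_3^2-F(y_1,y_2),\qquad F=F_0+(\text{terms of lower weight}),\qquad \{y_1,y_2\}=2\lambda y_3 .
\]
Since $y_3^2=F_0$ is Du Val, $F_0$ is a weighted homogeneous simple curve singularity. If it has multiplicity two, completing a second square over $\bar k$ puts it in the form $A_r$. If it has multiplicity three, a weight-preserving substitution over $\bar k$ puts it in one of the forms $D_r$, $E_6$, $E_7$, $E_8$, see \cite{AGV}.

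Now rescale $y_1,y_2$ as in (\ref{rescale}), and put $\cR=\{\cL_1,\cL_2\}$. In the resulting formula for $\cR^2$, every coefficient acquires a power of $h$ with exponent at least $2(w_1+w_2)-w=2a>0$. So all denominators can be cleared. The set $\cL_1,\cL_2,\cR$ generates $A_k$, and it is complete by Section~\ref{closure}.

\subsection{The structure theorem}

It remains to write down the relations when some $y\in A_k\setminus k$ acts locally nilpotently. Multiply it by a polynomial in $\cH$ to get $\cL_2\in A$, and let $Z$ be the centralizer of $\cL_2$ in $A_k$. It is algebraic over $k(\cL_2)$, so $Z\ne A_k$. By nilpotence there is $y'$ with $0\neq\{y',\cL_2\}\in Z$. Every nonzero element of $Z$ divides, in $Z$, a nonzero element of $k[\cL_2]$. So a multiple of $y'$ by an element of $Z$ is a constant $\cL_1\in A$ for which $\cR=\{\cL_1,\cL_2\}$ is a nonzero polynomial in $\cH,\cL_2$. Since $\{\cL_1/\cR,\cL_2\}=1$, Taylor's formula gives $A_k[\cR^{-1}]=Z[\cR^{-1}][\cL_1]$.

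In summary:

\begin{theorem}\label{main}
Every 2D superintegrable system satisfying \eqref{nonnull} has polynomial constants of the motion $\cL_1,\cL_2$, with $\cR=\{\cL_1,\cL_2\}\ne0$, that obey the structure relations \eqref{structure} for a polynomial $F$ over $k_0$. They can be chosen so that one of the following holds.
\begin{itemize}
\item[\rm(i)] \emph{(Kleinian case.)} The set $\cL_1,\cL_2,\cR$ is complete, and $\cR^2=F$ is the only relation. For suitable positive weights of $\cL_1,\cL_2$, the part of $F$ of highest weight is brought to one of the forms \eqref{ADE} by a weight-preserving substitution over $\bar k$.
\item[\rm(ii)] \emph{(Nilpotent case.)} The constant $\cL_2$ acts locally nilpotently on $A$, and $\cR$ is a polynomial in $\cH,\cL_2$. Moreover $A_k[\cR^{-1}]=Z[\cR^{-1}][\cL_1]$, where $Z$ is the centralizer of $\cL_2$.
\end{itemize}
\end{theorem}

The type in case (i) does not depend on the choices. For generic complex energy $\varepsilon$, weighted rescaling shows that the end of the surface $\cR^2=F(\varepsilon,\cL_1,\cL_2)$ is diffeomorphic to that of the Kleinian singularity. So its fundamental group at infinity is the corresponding finite subgroup of $SL(2,\C)$, and this group determines the type.

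The two cases can overlap only in type $A$. Indeed, a nonzero locally nilpotent derivation of $A_k$ induces one of $G$, and a normal affine surface with such a derivation has only cyclic quotient singularities \cite{Miy}.

\subsection{Bounded motion, and raising and lowering symmetries}

Suppose that the system is real and that some regular energy level has a compact component. The nearby levels then have compact components too, and these fill an open set. In case (ii) the flow of $\cL_2$ would be complete on each of them. Along this flow $\cL_1$ changes at the constant rate $\cR$, and it is bounded. So $\cR$ would vanish on an open set, which is impossible. We conclude:

\begin{theorem}\label{bounded}
If a real 2D superintegrable system satisfies \eqref{nonnull} and some regular energy level has a compact component, then its symmetry algebra is of type $A_r$, $D_r$, $E_6$, $E_7$ or $E_8$.
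\end{theorem}

In types $A$ and $D$, the weights show that the normal form of $F$ over $\bar k$ is quadratic in $\cL_1$:
\[
\cR^2=f_2(\cL_2)\,\cL_1^2+2f_1(\cL_2)\,\cL_1+f_0(\cL_2).
\]
The polynomial $f_2$ has degree $0$ in type $A$ and degree $1$ in type $D$. From (\ref{structure}) we obtain
\[
\cJ^\pm=f_2\cL_1+f_1\pm\sqrt{f_2}\,\cR,\qquad
\{\cL_2,\cJ^\pm\}=\mp\sqrt{f_2}\,\cJ^\pm,\qquad
\cJ^+\cJ^-=f_1^2-f_0f_2 .
\]
In type $D$ these are raising and lowering symmetries of exactly the form found in \cite{KM11,KM12}, including the square root of $\cL_2$. There they came from action-angle variables in separable coordinates. Here they come from the type of the algebra alone. For instance, the relation for $\cR_2^2$ in \cite[Section~5]{KM12} belongs to the 2D angular part of the 4-parameter Kepler--Coulomb system with $k_j=p_j/q_j$, and it has the form $D_r$ with $r=2(p_1q_2+p_2q_1)$.

\section{Superintegrable systems of every type}\label{examples}

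\subsection{The anisotropic oscillator}

Let $z_1=p_1+ix_1$, $z_2=p_2+irx_2$ and $\cH=|z_1|^2+|z_2|^2$, for an integer $r\geq1$. In flat space, a symmetric tensor whose symmetrized derivative is polynomial is itself polynomial. Working down from the leading term, we see that every element of $A$ is a polynomial in the $z_j,\bar z_j$. It is invariant under $(z_1,z_2)\mapsto(e^{i\theta}z_1,e^{ir\theta}z_2)$. So $A$ is generated by $\cH$, $\cL_1=\operatorname{Re}(z_1^r\bar z_2)$, $\cL_2=|z_1|^2$ and $\cR$, with
\[
\cR^2=4r^2\big(\cL_2^r(\cH-\cL_2)-\cL_1^2\big).
\]
This is type $A_r$.

\subsection{Deformations of the round sphere}

Let $\Gamma\subset SO(3)$ be one of the groups below, acting on $J\in\R^3$. Classically, its invariants are generated by $|J|^2$ and three forms $y_j$ of degrees $w_j$, with one relation $y_3^2=F(|J|^2,y_1,y_2)$. The polynomial $F(0,y_1,y_2)$ is a simple singularity.
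\[
\begin{array}{l|c|c}
\Gamma&(w_1,w_2,w_3)&\text{type}\\\hline
\text{dihedral of order }2m,\ m\ge2&(2,m,m+1)&D_{m+2}\\
\text{tetrahedral}&(3,4,6)&E_6\\
\text{octahedral}&(4,6,9)&E_7\\
\text{icosahedral}&(6,10,15)&E_8
\end{array}
\]
In each case $w_3=w_1+w_2-1$. Let $W_t\subset\C^3$ be the surface $y_3^2=F(1,y_1,y_2)+t$, with the form $\omega_t=dy_1\wedge dy_2/y_3$. Then $W_0$ is the quotient of the complex sphere by $\Gamma$, and $\omega_0$ pulls back to a constant multiple of the area form. For small $t\ne0$, the surface $W_t$ is smooth. By weighted rescaling it is diffeomorphic to the Milnor fiber of the singularity, so it is simply connected.

We reverse the construction of Section~\ref{surface}. Let $\mathcal P_t$ be the set of triples $\xi=(\xi_1,\xi_2,\xi_3)$ of real binary forms in $(s_1,s_2)$, of degrees $w_j$, such that
\begin{equation}\label{forms}
\xi_3^2=F(s_1^2+s_2^2,\xi_1,\xi_2)+t\,(s_1^2+s_2^2)^{w_3}.
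\end{equation}
These are $2w_3+1$ equations in $2w_3+4$ unknowns. For $t=0$, each orthonormal pair $\mathbf e,\mathbf f\in\R^3$ gives a solution $\xi_j=y_j(s_1\mathbf e+s_2\mathbf f)$. Fix a pair whose plane neither contains nor is orthogonal to a rotation axis of $\Gamma$.

The map $\C^3\to\C^3/\Gamma$ is a local isomorphism along the complexified plane, away from the origin. So a solution of the linearization of (\ref{forms}) lifts to a holomorphic map $\dot J:\C^2\setminus0\to\C^3$, homogeneous of degree one, with $(s_1\mathbf e+s_2\mathbf f)\cdot\dot J=0$. By Hartogs' theorem $\dot J$ is linear. The solutions of the linearization therefore form a space of dimension three, and (\ref{forms}) has maximal rank.

Rotations of $(s_1,s_2)$ act freely at the chosen solution. We restrict to a neighborhood of its orbit and to small real $t$. Then $\mathcal P_t$ is a circle bundle over a disc $M$, depending analytically on $t$. Let $\zeta$ generate the rotations, let $\mathrm{ev}(\xi)=\xi(1,0)\in W_t$, and put
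\[
\sigma=\mathrm{ev}^*\omega_t,\qquad\theta=\iota_\zeta\sigma,\qquad\theta'=\mathrm{Lie}_\zeta\,\theta .
\]
The half-turn multiplies $\xi_j$ by $(-1)^{w_j}$, so it changes the signs of $\sigma$, $\theta$ and $\theta'$.

We claim that $\mathrm{Lie}_\zeta\,\theta'=-\theta$. Evaluate the forms at $(\cos\phi,\sin\phi)$, and let $\dot\xi$ be tangent to $\mathcal P_t$ at $\xi$. The value of $\theta$ on $\dot\xi$, rotated through $\phi$, is $\omega_t(\partial_\phi\xi,\dot\xi)$. This is a Laurent polynomial in $u=e^{i\phi}$, because the complex curve $\xi$ lies in the smooth part of $W_t$.

To bound its degree, write $\Phi=y_3^2-F$. Up to a constant factor, $\omega_t$ equals each of the three cyclic expressions $dy_i\wedge dy_j/\Phi_{y_l}$. The numerator has degree at most $w_i+w_j$ in $u^{\pm1}$. The extreme coefficients of $\xi$ give nonzero points of the Kleinian singularity, and these are smooth points. So at each of $u=0,\infty$ some denominator has degree exactly $2w_3-w_l$. The Laurent polynomial thus has degree at most $w_1+w_2-w_3=1$ in $u^{\pm1}$. It is odd, so it is a combination of $\cos\phi$ and $\sin\phi$. This proves the claim.

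It follows that $g_t=\theta^2+\theta'^2$ descends to $M$. At $t=0$, put $\mathbf n=\mathbf e\times\mathbf f$. Up to a common constant, $\theta=\mathbf n\cdot d\mathbf e$ and $\theta'=\mathbf n\cdot d\mathbf f$, so $g_0$ is a round metric. Hence $g_t$ is Riemannian for small $t$. The form $\theta'$ identifies $\mathcal P_t$ with its unit cotangent bundle, and becomes the Liouville form.

Since $\sigma$ is closed, $\mathrm{Lie}_\zeta\,\sigma=d\theta$. So $\sigma+d\theta'$ is invariant under rotations. It also changes sign under the half-turn, and therefore
\[
\sigma=-d\theta' .
\]
Thus the geodesic flow runs along the kernel of $\sigma$, and the functions $y_j\circ\mathrm{ev}$ are constant on geodesics. On each cotangent circle they are the forms $\xi_j$. So they are Killing tensors $\cL_1,\cL_2,\cR$ of ranks $w_1,w_2,w_3$. By the definition of $\omega_t$ and homogeneity,
\begin{equation}\label{deformed}
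\{\cL_1,\cL_2\}=\cR,\qquad\cR^2=F(\cH,\cL_1,\cL_2)+t\,\cH^{w_3}.
\end{equation}

\subsection{The full symmetry algebra}

We show that for most $t$ there are no other constants. Let $A(t)$ be the symmetry algebra of $g_t$, and $A_0(t)$ the subalgebra generated by $\cH,\cL_1,\cL_2,\cR$.

Killing tensors of rank $m$ are determined by a finite jet at one point. The admissible jets are the solutions of linear equations that are analytic in $t$. So there is an analytic vector bundle of Killing tensors over the $t$-interval, with fibers $U_m(t)$, that contains all Killing tensors of rank $m$ for $t$ outside a discrete set. By continuity, $\bigoplus_mU_m(t)$ is a module over $A_0(t)$ for every $t$.

The Killing tensors of the round metric are the polynomials in $J$ \cite{Tho}, and $\R[J]$ is finite over $\R[J]^\Gamma=A_0(0)$. So the submodule $\bigoplus U_m(0)$ is generated in ranks at most some $m_0$. For $m>m_0$ the multiplication map
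\[
U_{m-2}(t)\oplus\bigoplus_{j=1}^3U_{m-w_j}(t)\longrightarrow U_m(t)
\]
is onto at $t=0$, hence outside a discrete set. Therefore $A(t)$ is finite over $A_0(t)$ for all but countably many $t$.

For such a $t\neq0$, extend scalars to $\bar k$ and rescale by $\sqrt\cH$. We get a finite morphism from the normal surface $W$ of Section~\ref{relations} to $W_t$. It preserves the 2-forms, so it is unramified at the smooth points of $W$. By purity of the branch locus it is \'etale. Since $W_t$ is simply connected, it is an isomorphism. So $A(t)$ and $A_0(t)$ have the same field of fractions. The hypersurface (\ref{deformed}) is singular only at the origin, so $A_0(t)$ is normal, and $A(t)=A_0(t)$. In summary:

\begin{theorem}\label{exist}
Every type in \eqref{ADE} occurs for a real Riemannian superintegrable system. For each group in the table and all but countably many small $t$, the Killing tensors of $g_t$ are generated by $\cH$ and three tensors of ranks $w_1,w_2,w_3$, with the structure relations \eqref{deformed}.
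\end{theorem}

The metrics of type $E$ have no constants of order one or two other than polynomials in $\cH$, so their Hamilton--Jacobi equations do not separate. In type $E_8$ the first constant independent of $\cH$ has order six.

\section{Final comments}\label{final}

For classical systems in 2D, the structure relations (\ref{structure}) of the 2nd order theory persist at every order. Outside the nilpotent case, the symmetry algebra either has raising and lowering symmetries of the kind used in \cite{KM11,KM12}, or belongs to one of three exceptional types. The order of the system places no further condition on the list, because the weights in Theorem~\ref{main} come from the curve $B$ and need not be the orders in the momenta.

Some questions remain. Our generators give every constant after one polynomial in $\cH$ is inverted, and we have not shown that $A$ itself is always finitely generated. We have not treated potentials with nonzero null gradient, nor listed the algebras of the nilpotent case up to isomorphism. For $n\ge3$ we have proved only rational closure. The step that is special to $n=2$ is the use of the Hodge index theorem to contract the hidden curves.

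We also make no claim about quantum systems. Our proof uses the normality of $A_k$, and the algebra of symbols of the symmetry operators need not be normal. It is natural to ask how far the quantum symmetry algebras can differ from the noncommutative deformations of Kleinian singularities.

\end{document}
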